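\documentclass[11pt,reqno]{amsart}

\usepackage[margin=2.9cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\hd}{\dim_{\mathrm{H}}}
\newcommand{\ad}{\dim_{\mathrm{A}}}
\newcommand{\ubd}{\overline{\dim}_{\mathrm{B}}}
\newcommand{\chd}{\operatorname{Cdim}_{\mathrm{H}}}
\newcommand{\cad}{\operatorname{Cdim}_{\mathrm{A}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Mod}{Mod}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

\begin{document}

\title{On the conformal dimension of microsets}
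\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study what the microsets of a compact set $F\subset\R^d$ say about the dimensions of its quasisymmetric images. We prove that the conformal Assouad dimension of $F$ is the largest conformal Hausdorff dimension of a microset. We then characterise the sets whose Assouad dimension $s>0$ cannot be lowered by a quasisymmetric map: they are exactly the sets with a microset containing an $s$-dimensional product of a compact set and a line segment. In every other case the dimension is lowered by a quasiconformal self-map of $\R^d$ with dilatation arbitrarily close to one. Such maps also lower the Hausdorff, packing and upper box dimensions when these exceed the dimensions of all the products. No regularity of $F$ is assumed.
\end{abstract}

\maketitle

\section{Introduction}

A microset of a compact set $F\subset\R^d$ is a limit of magnified pieces of $F$. By a theorem of Furstenberg \cite{Fu}, see also \cite{KOR}, the Assouad dimension of $F$ is the largest Hausdorff dimension of a microset. Fraser, Howroyd, K\"aenm\"aki and Yu \cite{FHKY} proved that the lower dimension is the smallest one, as part of a programme of finding out which geometric properties of a set can be read from its tangents. Their questions on the range of dimensions and on the Hausdorff measures of microsets have since been answered in \cite{BEK,BOR}. In this paper we take up the programme for quasisymmetric geometry.

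The conformal Hausdorff and conformal Assouad dimensions of a set are the infima of the corresponding dimensions of its quasisymmetric images. These invariants go back to Pansu \cite{P}. The standard way to bound the conformal Assouad dimension from below is to find a tangent of large conformal dimension; see \cite[Chapter 6]{MT}. Our first result says that this method always gives the exact value, even if one uses only the Hausdorff dimension on the tangents.

\begin{thm}\label{thm:max}
Every compact set $F\subset\R^d$ satisfies
\[
\cad F=\max_{E\in\cG_F}\chd E=\max_{E\in\cG_F}\cad E.
\]
Moreover, if $p=\cad F>0$, then there is $E\in\cG_F$ all of whose quasisymmetric images have positive $p$-dimensional Hausdorff measure.
\end{thm}

Here $\chd$ and $\cad$ denote the two conformal dimensions and $\cG_F$ is the gallery of microsets of $F$; the definitions are in Section \ref{sec:prelim}. The formula extends to all compact doubling metric spaces, see Section \ref{sec:metric}. It shows in particular that $\chd F=\cad F$ if every microset embeds quasisymmetrically in $F$. This equality was proved for a class of quasiself-similar spaces by Eriksson-Bique \cite{E}. Our proof of Theorem \ref{thm:max} combines his idea of repeatedly replacing balls by weighted covers with a compactness argument and a modulus criterion of Carrasco Piaggio \cite{CP} and Murugan \cite{Mu}.

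A set $F$ is called \emph{minimal} if $\cad F=\ad F$, and it is a basic problem to decide which sets are minimal. By a \emph{comb} we mean a set $A+Ie$, where $e$ is a unit vector, $A\subset e^\perp$ is non-empty and compact, and $I$ is a non-degenerate compact interval. The Hausdorff dimension of a comb cannot be lowered by a quasisymmetric map \cite{T,BT}. Hence $F$ is minimal if one of its microsets contains a comb of dimension $\ad F$. This is the mechanism behind the minimality of self-affine sets in \cite{Ma,KOR,BKR}. Our main result shows that there is no other mechanism, and that minimality can be tested with small deformations of the ambient space.

\begin{thm}\label{thm:minimal}
Let $F\subset\R^d$ be a compact set with $s=\ad F>0$. The following are equivalent.
\begin{enumerate}
\item $\cad F=s$.
\item For some $K>1$, every $K$-quasiconformal map $f\colon\R^d\to\R^d$ satisfies $\ad f(F)\ge s$.
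\item Some $E\in\cG_F$ contains a comb of positive $s$-dimensional Hausdorff measure.
\item Some $E\in\cG_F$ contains a comb of Hausdorff dimension $s$.
\end{enumerate}
\end{thm}

The closest earlier work concerns Ahlfors regular spaces. Keith and Laakso \cite{KL} proved that an Ahlfors $s$-regular space with $s\ge1$ is minimal if and only if it has a weak tangent carrying a curve family of positive $s$-modulus. David and Eriksson-Bique \cite{DE} showed that in Euclidean space such a curve family forces a tangent to split off a line. So for Ahlfors regular sets the equivalence of (1) and (4) is essentially known. The general case cannot be reduced to this one, since there are sets of almost full Assouad dimension whose microsets have no Ahlfors regular subsets of positive dimension \cite{BOR}.

The modulus method lowers dimension by producing an abstract metric, and so it does not address condition (2), even for regular sets. The difference is a real one. A self-similar Antoine necklace in $\R^3$ has conformal Assouad dimension zero, while its image under any homeomorphism of $\R^3$ has Hausdorff dimension at least one; see \cite{MT}. Theorem \ref{thm:minimal} shows that such a gap can occur only when there is no optimal quasiconformal image.

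\begin{cor}\label{cor:attain}
Let $F\subset\R^d$ be compact. If the infimum of $\ad f(F)$ over all quasiconformal maps $f\colon\R^d\to\R^d$ is attained, then it equals $\cad F$.
\end{cor}

We deduce Theorem \ref{thm:minimal} from the following result, which treats the other usual dimensions at the same time.

\begin{thm}\label{thm:lower}
Let $F\subset\R^d$ be compact and let $t>0$. Suppose that every comb contained in a member of $\cG_F$ has zero $t$-dimensional Hausdorff measure. Then for every $K>1$ there is a $K$-quasiconformal map $f\colon\R^d\to\R^d$ such that
\[
\dim f(Z)<\dim Z\qquad\text{for all } Z\subseteq F \text{ with } \dim Z\ge t,
\]
where $\dim$ is any of the Hausdorff, packing, upper box and Assouad dimensions.
\end{thm}

Thus a compact set with $\chd F=\hd F>0$ must also have a comb of dimension at least $\hd F$ in a microset. Earlier constructions of quasiconformal maps which lower dimension include those of Kovalev \cite{Ko} for sets of dimension less than one and of Tyson and Wu \cite{TW} for gaskets. They give much larger reductions, but only for these classes of sets.

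The proof of Theorem \ref{thm:lower} is self-contained. If there are no large combs, then at most points and scales of $F$ every direction leads to a hole. We can therefore squeeze $F$ in any direction we like and put the compensating expansion in a hole. At each step we squeeze in the direction which the previous steps have stretched most. The Jacobian then decays on most of $F$, while the distortion does not accumulate.

\section{Preliminaries}\label{sec:prelim}

\subsection{Dimensions}
The compact set $F$ is always non-empty. We write $B(x,r)$ for a closed ball, $2B$ for the concentric ball of twice the radius of $B$, and $A_\delta$ for the closed $\delta$-neighbourhood of $A$. Let $N_\rho(A)$ be the least number of sets of diameter at most $\rho$ which cover $A$. The \emph{Assouad dimension} $\ad A$ is the infimum of those $s\ge0$ for which there is $C$ such that
\[
N_\rho(A\cap B(x,R))\le C(R/\rho)^s\qquad\text{for all } x\in A \text{ and } 0<\rho<R.
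\]
The \emph{upper box dimension} of a bounded set is $\ubd A=\limsup_{\rho\to0}\log N_\rho(A)/\log(1/\rho)$. The \emph{packing dimension} is the infimum of $\sup_j\ubd A_j$ over all countable decompositions $A=\bigcup_jA_j$ into bounded sets. Hausdorff measure and dimension are denoted by $\cH^s$ and $\hd$. We refer to \cite{Fr} for background.

A homeomorphism $g$ between metric spaces is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
\[
\frac{\dist(g(x),g(y))}{\dist(g(x),g(z))}\le\eta\left(\frac{\dist(x,y)}{\dist(x,z)}\right)
\]
whenever $x\neq z$. We let $\chd A$ and $\cad A$ be the infima of $\hd Y$ and $\ad Y$ over all metric spaces $Y$ which are quasisymmetric images of $A$. Both are monotone under inclusion, and $\chd A\le\cad A$.

We call a homeomorphism $f$ of $\R^d$ \emph{$K$-quasiconformal} if
\begin{equation}\label{eq:qc}
|f(x)-f(y)|\le K|f(x)-f(z)|\qquad\text{whenever } |x-y|\le|x-z|.
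\end{equation}
A homeomorphism of $\R^d$ satisfies this for some $K$ if and only if it is quasisymmetric \cite[Theorem 10.19]{H}. Condition \eqref{eq:qc} is meaningful for $d=1$. For $d\ge2$ it implies that the linear dilatation is at most $K$, so our theorems also hold with the usual definitions.

We need the following theorem of Tyson \cite{T} and Bishop and Tyson \cite{BT}; see also \cite[Section 4.1]{MT}.

\begin{thm}\label{thm:comb}
Every comb $\Pi\subset\R^d$ satisfies $\chd\Pi=\hd\Pi$.
\end{thm}

\subsection{Microsets and blow-ups}
We use the conventions of \cite{FHKY}.

\begin{defn}
A \emph{microset} of $F$ is a limit in the Hausdorff metric of sets $(\lambda_kF+v_k)\cap[0,1]^d$, where $\lambda_k\ge1$ and $v_k\in\R^d$. The \emph{gallery} $\cG_F$ consists of the microsets which meet $(0,1)^d$.
\end{defn}

By \cite[Propositions 6.1.5 and 6.1.7],
\begin{equation}\label{eq:mono}
\ad E\le\ad F\quad\text{and}\quad\cad E\le\cad F\qquad\text{for all } E\in\cG_F.
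\end{equation}

It is convenient to remove the boundary of the cube from the picture. For closed, possibly empty, subsets of $\R^d$ write $T_k\to T$ if every point of $T$ is a limit of points $x_k\in T_k$, and every limit of such points along a subsequence belongs to $T$. This makes the closed sets a compact metrisable space. We will use the following immediate property:
\begin{equation}\label{eq:miss}
\begin{gathered}
\text{if a compact set misses $T$, then it misses $T'_\delta$}\\
\text{for some $\delta>0$ and all $T'$ in a neighbourhood of $T$.}
\end{gathered}
\end{equation}
A \emph{blow-up} of $F$ is a limit of sets $\lambda_kF+v_k$ with $\lambda_k\to\infty$. The collection of blow-ups is denoted by $\cT_F$. It is invariant under homotheties and does not change when $F$ is replaced by $\lambda F$.

\begin{lma}\label{lma:blow}
The collection $\cT_F$ is compact, and each of its neighbourhoods contains $\lambda F+v$ for all sufficiently large $\lambda$ and all $v$. Every non-empty compact subset of a blow-up is homothetic to a subset of a member of $\cG_F$.
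\end{lma}

\begin{proof}
The first two claims hold because $\cT_F$ is the decreasing intersection of the closures of $\{\lambda F+v:\lambda\ge n,\ v\in\R^d\}$. For the last one, we may assume after a homothety that the compact set lies in $T\cap(0,1)^d$, where $T=\lim_k(\lambda_kF+v_k)$. It is then contained in every subsequential Hausdorff limit of $(\lambda_kF+v_k)\cap[0,1]^d$.
\end{proof}

The microsets in Theorems \ref{thm:max} and \ref{thm:minimal} will come from this lemma, so they can be chosen with $\lambda_k\to\infty$.

\section{Weighted families of balls}\label{sec:weights}

This section contains the two lemmas needed for Theorem \ref{thm:max}. A \emph{curve} is a continuous map from a compact interval to $\R^d$. It \emph{crosses} a ball $B$ if it meets both $B$ and $\partial(2B)$.

\begin{defn}
A \emph{weighted family} is a finite list $\cB=(B_i,w_i)_i$ of balls and non-negative numbers. Its \emph{$p$-mass} is $\sum_iw_i^p$. For a curve $\gamma$ we set
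\[
L_\cB(\gamma)=\max\sum_kw_{i_k},
\]
where the maximum is over all choices of parameter intervals $I_k$ with disjoint interiors and indices $i_k$, not necessarily distinct, such that $\gamma|_{I_k}$ crosses $B_{i_k}$.
\end{defn}

The maximum exists since, by uniform continuity of $\gamma$, the number of intervals is bounded.

\begin{lma}\label{lma:cover}
Let $p>0$ and let $T\subset\R^d$ be closed. Suppose that $E=T\cap B(0,2)$ is empty or has a quasisymmetric image of zero $\cH^p$ measure. Then there are a weighted family $\cB$ with radii at most $1/2$ and $p$-mass at most $1/4$, a number $\delta>0$, and a neighbourhood $\mathcal U$ of $T$ such that $L_\cB(\gamma)\ge1$ whenever $T'\in\mathcal U$ and $\gamma$ is a curve in $T'_\delta$ which crosses $B(0,1)$.
\end{lma}

\begin{proof}
Let $S=\partial B(0,2)$. If $T$ misses $B(0,1)$ or $S$, then by \eqref{eq:miss} we can arrange that there are no such curves. Otherwise let $g$ be a quasisymmetric map on $E$ with $\cH^p(g(E))=0$, and let $\Delta>0$ be the distance between $g(E\cap B(0,1))$ and $g(E\cap S)$.

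Given $\varepsilon>0$, cover $E$ by finitely many non-empty relatively open sets $V_i$ with $\sum_i(\diam g(V_i))^p<\varepsilon$, and pick $x_i\in V_i$. If $V_i$ has more than one point, let $B_i=B(x_i,2\diam V_i)$. Some point of $V_i$ is at distance at least $\frac13\diam V_i$ from $x_i$, so quasisymmetry gives
\[
\diam g(E\cap2B_i)\le2\eta(12)\diam g(V_i).
\]
If $V_i=\{x_i\}$, take a ball $B_i$ centred at $x_i$, of radius at most $1/2$, with $E\cap2B_i=\{x_i\}$. The same inequality then holds. Put
\[
w_i=2\Delta^{-1}\diam g(E\cap2B_i).
\]
For small $\varepsilon$ the $p$-mass is at most $1/4$, so that $w_i\le1$, and the radii are at most $1/2$ because $g^{-1}$ is uniformly continuous.

Choose $\mathcal U$ and $\delta$ by applying \eqref{eq:miss} to $B(0,2)\setminus\bigcup_i\operatorname{int}B_i$, which misses $T$, and to all those sets among
\[
2B_i\cap B(0,1),\qquad 2B_i\cap S,\qquad 2B_i\cap2B_j\cap B(0,2)
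\]
which miss $T$. Let $\gamma$ be a curve as in the statement. After restricting and reparametrising, we may assume that $\gamma\colon[0,1]\to B(0,2)$ starts in $B(0,1)$ and ends in $S$. It is then covered by the balls $B_i$.

Set $t_0=0$. Given $t_{k-1}$, choose $i_k$ with $\gamma(t_{k-1})\in B_{i_k}$ and let $t_k$ be the first later time at which $\gamma$ meets $\partial(2B_{i_k})$. By uniform continuity we reach an index $k=m$ for which there is no such time, and then $\gamma(1)\in2B_{i_m}$. By the choice of $\mathcal U$ and $\delta$, consecutive sets in the list $E\cap2B_{i_1},\dots,E\cap2B_{i_m}$ intersect, the first meets $B(0,1)$, and the last meets $S$. The triangle inequality in $g(E)$ gives $\sum_{k\le m}w_{i_k}\ge2$. Therefore $L_\cB(\gamma)\ge\sum_{k<m}w_{i_k}\ge1$.
\end{proof}

The balls in Lemma \ref{lma:cover} may have very different sizes. We equalise them by a replacement procedure modelled on that of \cite{E}.

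\begin{lma}\label{lma:replace}
Let $q,\delta>0$ and $0<\sigma\le1/2$. Suppose that for every ball $B$ of radius $r\le1$ there is a weighted family $\cB(B)$, with radii in $[\sigma r,r/2]$ and $q$-mass at most $1/2$, such that $L_{\cB(B)}(\gamma)\ge1$ for all curves $\gamma$ in $F_{\delta r}$ which cross $B$.

Then for every such ball and every $0<\rho<r$ there is a weighted family $\cB$, with radii in $[\sigma\rho,\rho]$ and $q$-mass at most $(\rho/r)^{\log2/\log(1/\sigma)}$, such that $L_\cB(\gamma)\ge1$ for all curves $\gamma$ in $F_{\delta\rho}$ which cross $B$.
\end{lma}

\begin{proof}
Start with the single entry $(B,1)$, of generation zero. As long as there is an entry $(B',w)$ of radius greater than $\rho$, replace it by the entries of $\cB(B')$ with their weights multiplied by $w$, and assign them to the next generation. The process ends with all radii in $[\sigma\rho,\rho]$.

A replacement does not decrease $L_\cB(\gamma)$ for a curve $\gamma$ in $F_{\delta\rho}$, since the hypothesis applies to each subcurve which crosses $B'$. It does not increase $\sum_i2^{j_i}w_i^q$, where $j_i$ is the generation of the $i$th entry, so this sum is at most $1$. At the end $\sigma^{j_i}r\le\rho$ for every $i$, which gives the bound on the $q$-mass.
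\end{proof}

\section{Conformal Assouad dimension and microsets}\label{sec:max}

We first state the modulus criterion. Fix an increasing sequence of maximal $6^{-n}$-separated sets $X_n\subseteq F$, $n\ge0$. Join two points of $X_n$ by an edge if the balls in $F$ of radius $6\cdot6^{-n}$ around them intersect. For $x\in X_n$, let $\Gamma_{n,k}(x)$ be the family of simple paths in the graph $X_{n+k}$ which start in $B(x,6^{-n})$ and end at distance at least $2\cdot6^{-n}$ from $x$. Define
\[
\Mod_q\Gamma_{n,k}(x)=\inf_\varphi\sum_{v\in X_{n+k}}\varphi(v)^q,
\]
where the infimum is over all $\varphi\ge0$ whose sum along each path of $\Gamma_{n,k}(x)$ is at least $1$. The following is the main theorem of Murugan \cite{Mu}, with a particular choice of the parameters, on which the critical exponent does not depend. For uniformly perfect sets it is due to Carrasco Piaggio \cite{CP}, and independently to Keith and Kleiner.

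\begin{thm}\label{thm:modulus}
For every compact set $F\subset\R^d$,
\[
\cad F=\inf\Big\{q>0:\liminf_{k\to\infty}\ \sup_{n\ge0,\ x\in X_n}\Mod_q\Gamma_{n,k}(x)=0\Big\}.
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:max}]
Let $p=\cad F$. By \eqref{eq:mono} we have $\chd E\le\cad E\le p$ for all $E\in\cG_F$. It therefore suffices to assume $p>0$ and prove the last assertion.

Suppose that it fails. By Lemma \ref{lma:blow}, every $T\in\cT_F$ satisfies the hypothesis of Lemma \ref{lma:cover}. Finitely many of the resulting neighbourhoods, which we take to be open, cover $\cT_F$. Replacing $F$ by a large multiple, we may assume that they contain $(F-x)/r$ for all $x\in\R^d$ and $r\le1$. Only finitely many weighted families are involved. Hence there are $0<q<p$ and $0<\sigma\le1/2$ such that all of them have $q$-mass at most $1/2$ and radii at least $\sigma$. Taking the smallest of the numbers $\delta$ and rescaling, we obtain the hypothesis of Lemma \ref{lma:replace}.

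Let $x\in X_n$, and put $h=6^{-n-k}$ and $\rho=Ah$, where $A=\max\{12/\delta,13/\sigma\}$. When $6^k>A$, Lemma \ref{lma:replace} gives a family $\cB=(B_i,w_i)_i$ for the ball $B(x,6^{-n})$ and this $\rho$. For $v\in X_{n+k}$ set
\[
\varphi(v)=\max\{w_i:v\in2B_i\},
\]
with $\max\emptyset=0$.

A path in $\Gamma_{n,k}(x)$ defines a polygonal curve $\gamma$ with edges of length at most $12h$. This curve lies in $F_{\delta\rho}$ and crosses $B(x,6^{-n})$, so $L_\cB(\gamma)\ge1$. A subcurve which crosses $B_i$ has a piece inside $2B_i$ of diameter at least $\sigma\rho>12h$. It therefore visits a vertex in $2B_i$ at an interior point of its parameter interval. As the path is simple, non-overlapping subcurves give different vertices. Thus the sum of $\varphi$ along the path is at least $1$.

Each ball $2B_i$ contains at most $(4A+1)^d$ points of $X_{n+k}$, and so
\[
\Mod_q\Gamma_{n,k}(x)\le(4A+1)^d\,(A6^{-k})^{\log2/\log(1/\sigma)}.
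\]
This tends to zero as $k\to\infty$, uniformly in $n$ and $x$. Theorem \ref{thm:modulus} gives $\cad F\le q<p$, a contradiction.
\end{proof}

\section{Free and blocked points}\label{sec:free}

We now begin the proof of Theorem \ref{thm:lower}, which does not use the previous two sections. Given an integer $M\ge4$, write $r_n=M^{-n}$. A \emph{cube of level $n\ge0$} is a half-open $M$-adic cube of side $r_n$, and its \emph{children} are the $M^d$ cubes of level $n+1$ inside it.

\begin{defn}
A point $x\in F$ is \emph{free at level $n$} if $x+[0,r_n]e\subset F_{r_{n+1}}$ for some unit vector $e$. Otherwise it is \emph{blocked at level $n$}.
\end{defn}

The next lemma says that free points are rare if there are no large combs.

\begin{lma}\label{lma:count}
Let $t>0$ and suppose that every comb contained in a blow-up of $F$ has zero $\cH^t$ measure. After replacing $F$ by a sufficiently large multiple, there are $0<\tau<t$ and an integer $M\ge4$ such that, for every $n\ge0$, each cube of level $n$ has at most $M^\tau/4$ children containing a point which is free at level $n$.
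\end{lma}

\begin{proof}
For a closed set $T$ and a unit vector $e$, consider the compact set
\[
W(T,e)=\{x\in B(0,1):x+[0,4]e\subset T\}.
\]
Suppose that $T\in\cT_F$ and $W(T,e)\ne\emptyset$, and let $A$ be the orthogonal projection of $W(T,e)$ to $e^\perp$. Then
\[
W(T,e)+2e\subset A+[1,3]e\subset T.
\]
Hence $\cH^t(W(T,e))=0$ for all $T\in\cT_F$. Cover $W(T,e)$ by finitely many open balls with radii $\rho_i\le1/2$ and $\sum_i\rho_i^t<1$. The same balls cover $W(T'_\delta,e')$ if $\delta$ is small and $(T',e')$ is close to $(T,e)$. Indeed, otherwise a sequence of uncovered points would converge to an uncovered point of $W(T,e)$.

By compactness, finitely many of these covers serve a whole neighbourhood of $\cT_F\times S^{d-1}$, and for these we can lower the exponent $t$ slightly. Replace $F$ by a large multiple as in Lemma \ref{lma:blow}. We obtain $0<u<t$ and $\delta,\sigma>0$ with the following property. For every ball $B$ of radius $\rho\le1$ and every unit vector $e$, the set
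\begin{equation}\label{eq:segments}
\{x\in B:x+[0,4\rho]e\subset F_{\delta\rho}\}
\end{equation}
is covered by finitely many balls with radii $\rho_i\in[\sigma\rho,\rho/2]$ and $\sum_i\rho_i^u\le\rho^u$.

Let $M>8/\delta$, let $P$ be a cube of level $n$, and put $\rho_*=2r_{n+1}/\delta<r_n/4$. Fix a finite $\delta/8$-dense set of unit vectors. For $e$ in this set, let $W_e$ consist of the points of $F\cap P$ which are free at level $n$ in some direction within $\delta/8$ of $e$. If $x\in W_e$ and $\rho_*\le\rho\le r_n/4$, then every point of $x+[0,4\rho]e$ is within $r_{n+1}+\delta\rho/2\le\delta\rho$ of $F$. Thus $W_e\cap B$ lies in the set \eqref{eq:segments} for every ball $B$ with radius in this range.

Cover $P$ by a bounded number of balls of radius $r_n/4$, and repeatedly replace each ball of radius at least $\rho_*$ by the corresponding cover of \eqref{eq:segments}. The sum of the $u$th powers of the radii does not increase. We end with a cover of $W_e$ by at most $CM^u$ balls with radii in $[\sigma\rho_*,\rho_*)$, where $C$ is independent of $M$ and $P$. Each of them meets at most $(4/\delta+2)^d$ children of $P$. Summing over $e$, we see that the lemma holds for any $\tau\in(u,t)$ and all large $M$.
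\end{proof}

\section{Squeezing a set quasiconformally}\label{sec:squeeze}

The following proposition is the core of the paper. It holds for every compact set. The number $a_n(x)$ should be thought of as the factor by which $f$ scales the ball $B(x,r_n)$.

\begin{prop}\label{prop:squeeze}
Let $F\subset\R^d$ be compact, let $M\ge4$ be an integer, and let $K>1$. There are a $K$-quasiconformal map $f\colon\R^d\to\R^d$, constants $C_1\ge1$ and $0<\kappa<1$, and functions $a_n\colon\R^d\to(0,\infty)$ with $a_0=1$, such that the following hold for all $n\ge0$ and $x,y\in\R^d$.
\begin{enumerate}
\item[(a)] $a_n(x)\le C_1a_{n+1}(x)$.
\item[(b)] If $|x-y|\le3dr_n$, then $a_n(y)\le C_1a_n(x)$ and $|f(x)-f(y)|\le C_1a_n(x)r_n$.
\item[(c)] If $|x-y|\ge r_n$, then $|f(x)-f(y)|\ge C_1^{-1}a_n(x)r_n$.
\item[(d)] If $x\in F$, then $a_{n+1}(x)\le a_n(x)$. If $x$ is blocked at level $n$, then $a_{n+1}(x)\le\kappa a_n(x)$.
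\end{enumerate}
\end{prop}

We need two elementary lemmas. The first gives a function supported in a thin wedge, which decreases along the wedge and returns to zero inside a hole at its wide end. It is in the spirit of the width functions of Alberti, Cs\"ornyei and Preiss \cite{ACP}. What matters here is that outside the hole the decrease controls the whole gradient.

\begin{lma}\label{lma:wedge}
Let $\nu=1/M$, let $\nu<\zeta\le1$, and let $e$ be a unit vector. There is a smooth function $u$ supported in $B(0,3)$, with $C^2$ norm bounded in terms of $d$ and $M$, such that
\[
\partial_eu\le-\frac{|\nabla u|}{25M}\ \text{ outside } B(\zeta e,\nu/2),\qquad |\nabla u|\ge1\ \text{ on } B(0,\nu/10).
\]
\end{lma}

\begin{proof}
Fix a smooth non-decreasing function $h$ on $\R$ with $h=0$ on $(-\infty,0]$ and $h'\ge1$ on $[1/4,\infty)$. Fix also a smooth function $\chi$ with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1/4,\infty)$. Write $y=y_1e+y'$ with $y'\perp e$, and set
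\[
q(y)=1+y_1-48\nu^{-2}|y'|^2,\qquad u(y)=-h(q(y))\,\chi\big((y_1-\zeta)/\nu\big).
\]
On the support of $u$ we have $-1\le y_1\le\zeta+\nu/4\le2$ and $|y'|\le\nu/4$. The part of the support where $y_1\ge\zeta$ lies in $B(\zeta e,\nu/2)$. On the remaining part $\nabla u=-h'(q)\nabla q$, where $\partial_eq=1$ and $|\nabla q|\le1+24M\le25M$. Finally, on $B(0,\nu/10)$ we have $y_1<\zeta$ and $q\ge1/4$.
\end{proof}

The second lemma gives a smooth way of measuring distortion. We write $\|A\|$ for the operator norm of a matrix and $|A|$ for its Hilbert--Schmidt norm. For a $d\times d$ matrix with $\det A>0$, put
\[
\Phi(A)=\frac d2\log\frac{|A|^2}{d}-\log\det A,\qquad S(A)=\frac{d\,A^TA}{|A|^2}-I,
\]
and let $\Lambda(A)\ge0$ be the largest eigenvalue of the traceless symmetric matrix $S(A)$.

\begin{lma}\label{lma:matrix}
For every $K>1$ there are $\varepsilon,b>0$ such that
\[
\Phi(A)\le2\varepsilon\ \Longrightarrow\ \|A\|\,\|A^{-1}\|\le\sqrt K,\qquad\quad
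\Phi(A)\ge\varepsilon\ \Longrightarrow\ \Lambda(A)\ge2b.
\]
Moreover, if $\|H\|\le1/2$, then, with constants depending only on $d$,
\begin{align*}
\log\det(I+H)&=\tr H+O(\|H\|^2),\\
\Phi(A(I+H))&=\Phi(A)+\tr(S(A)H)+O(\|H\|^2),\\
S(A(I+H))&=S(A)+O(\|H\|).
\end{align*}
\end{lma}

\begin{proof}
The eigenvalues $s_j>-1$ of $S(A)$ have sum zero, and the numbers $1+s_j$ are proportional to the squares of the singular values of $A$. We have $\Phi(A)=\frac12\sum_j(s_j-\log(1+s_j))$. Hence $\Phi(A)$ is small if and only if all $|s_j|$ are small. Since $|s_j|\le d\Lambda(A)$, both implications follow. For the expansions we may assume that $|A|=1$. They then follow from Taylor's theorem and
\[
|A(I+H)|^2=1+2\tr(A^TAH)+|AH|^2\ge1/4.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:squeeze}]
Take $\varepsilon$ and $b$ from Lemma \ref{lma:matrix}. The construction has a parameter $\theta>0$, which will be chosen sufficiently small in terms of $d$, $M$ and $K$. Throughout the proof, the constants in $O(\cdot)$ depend only on $d$ and $M$.

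\medskip\noindent\textbf{Step 1: the construction.}
We define smooth maps $f_n\colon\R^d\to\R^d$, starting from the identity $f_0$, and write $A_n=Df_n$. Suppose that $f_n$ has been defined and $\det A_n>0$ everywhere. Choose a maximal $r_{n+1}/10$-separated set $\{x_i\}$ of points which are blocked at level $n$. This set is finite and may be empty. Let $e_i$ be a unit vector with
\begin{equation}\label{eq:eigen}
S(A_n(x_i))e_i=\Lambda(A_n(x_i))e_i.
\end{equation}
Since $x_i\in F$ is blocked, there is a point $z_i=x_i+\zeta_ir_ne_i$ with $1/M<\zeta_i\le1$ and $\dist(z_i,F)>r_{n+1}$. Put $u_i(x)=r_nu((x-x_i)/r_n)$, where $u$ is given by Lemma \ref{lma:wedge} for $\zeta_i$ and $e_i$, and define
\[
f_{n+1}(x)=f_n(x)+\theta\sum_iu_i(x)A_n(x_i)e_i.
\]
The function $u_i$ is supported in $B(x_i,3r_n)$, and these balls have bounded overlap. Hence there is $C_0=C_0(d,M)$ such that, at every point,
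\begin{equation}\label{eq:overlap}
\sum_i\big(r_n^{-1}|u_i|+|\nabla u_i|+r_n\|D^2u_i\|\big)\le C_0.
\end{equation}
We write $G_n=\sum_i|\nabla u_i|\le C_0$.

\medskip\noindent\textbf{Step 2: the derivative varies slowly.}
We claim that $\det A_n>0$ and
\begin{equation}\label{eq:slow}
\|A_n^{-1}\partial_vA_n\|\le2C_0\theta/r_n
\end{equation}
everywhere, for all unit vectors $v$. This is clear for $n=0$. Assume it for $n$. The matrix $U(\xi)=A_n(x)^{-1}A_n(x+\xi v)$ satisfies $U(0)=I$ and $\|U'\|\le(2C_0\theta/r_n)\|U\|$. By Gr\"onwall's inequality,
\begin{equation}\label{eq:near}
A_n(x)^{-1}A_n(y)=I+O(\theta)\qquad\text{if } |x-y|\le3dr_n.
\end{equation}
For small $\theta$ this matrix has norm at most $2$. We have $A_{n+1}=A_n(I+H_n)$, where
\begin{equation}\label{eq:H}
\begin{split}
H_n(x)&=\theta\sum_iA_n(x)^{-1}A_n(x_i)e_i\nabla u_i(x)^T\\
&=\theta\sum_ie_i\nabla u_i(x)^T+O(\theta^2G_n(x)).
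\end{split}
\end{equation}
In particular $\|H_n\|\le2\theta G_n\le1/2$, and so $\det A_{n+1}>0$. Furthermore,
\[
A_{n+1}^{-1}\partial_vA_{n+1}=(I+H_n)^{-1}\Big(A_n^{-1}\partial_vA_n+\theta\sum_iA_n^{-1}A_n(x_i)e_i(\partial_v\nabla u_i)^T\Big).
\]
By \eqref{eq:overlap} and \eqref{eq:slow}, this has norm at most $8C_0\theta/r_n\le2C_0\theta/r_{n+1}$. The claim follows, and the construction can be continued for all $n$.

\medskip\noindent\textbf{Step 3: the Jacobian decreases near $F$.}
Suppose that $\dist(x,F)\le r_{n+1}/2$. Then $x$ lies outside all the balls $B(z_i,r_{n+1}/2)$, and Lemma \ref{lma:wedge} gives
\begin{equation}\label{eq:sign}
\partial_{e_i}u_i(x)\le-\frac{|\nabla u_i(x)|}{25M}\qquad\text{for every } i.
\end{equation}
Note that $\|H_n\|^2=O(\theta^2G_n)$. By \eqref{eq:H}, \eqref{eq:sign} and Lemma \ref{lma:matrix}, for small $\theta$ we have
\[
\log\frac{\det A_{n+1}(x)}{\det A_n(x)}=\theta\sum_i\partial_{e_i}u_i(x)+O(\theta^2G_n(x))\le-\frac{\theta G_n(x)}{50M}.
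\]
If $x$ is blocked at level $n$, then it is within $r_{n+1}/10$ of some $x_i$, and so $G_n(x)\ge1$. Define
\[
a_n=(\det A_n)^{1/d},\qquad\kappa=e^{-\theta/(50dM)}.
\]
We have proved (d). Property (a) follows from $\|H_n\|\le1/2$, and the first part of (b) follows from \eqref{eq:near}.

\medskip\noindent\textbf{Step 4: the distortion does not accumulate.}
We show that
\begin{equation}\label{eq:distortion}
\Phi(A_n(x))\le2\varepsilon\qquad\text{for all } x\in\R^d \text{ and } n\ge0.
\end{equation}
Fix $x$ and write $\Phi_n=\Phi(A_n(x))$. Then $\Phi_0=0$ and $\Phi_{n+1}=\Phi_n+O(\theta)$ for every $n$. If $\dist(x,F)>3r_n$, then $\Phi_{n+1}=\Phi_n$.

Suppose next that $\dist(x,F)\le r_{n+1}/2$ and $\Phi_n\ge\varepsilon$. If $\nabla u_i(x)\ne0$, then $S(A_n(x_i))=S(A_n(x))+O(\theta)$ by \eqref{eq:near} and Lemma \ref{lma:matrix}. For small $\theta$ this gives $\Lambda(A_n(x_i))\ge b$. Using \eqref{eq:H}, then \eqref{eq:eigen}, and then \eqref{eq:sign}, we obtain
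\begin{align*}
\Phi_{n+1}-\Phi_n&=\theta\sum_i\big\langle S(A_n(x_i))e_i,\nabla u_i(x)\big\rangle+O(\theta^2G_n(x))\\
&=\theta\sum_i\Lambda(A_n(x_i))\,\partial_{e_i}u_i(x)+O(\theta^2G_n(x))\\
&\le\Big(-\frac{b}{25M}+O(\theta)\Big)\theta G_n(x)\le0,
\end{align*}
provided that $\theta$ is small.

There remain the levels $n$ with $r_{n+1}/2<\dist(x,F)\le3r_n$. There are at most three of these, since $6M<M^3$. At all other levels we have shown that $\Phi_{n+1}\le\max\{\Phi_n,\varepsilon+O(\theta)\}$. Hence $\Phi_n\le\varepsilon+O(\theta)$ for all $n$, which gives \eqref{eq:distortion} for small $\theta$.

\medskip\noindent\textbf{Step 5: the limit map.}
By \eqref{eq:overlap} and \eqref{eq:near}, we have $|f_{n+1}(y)-f_n(y)|\le2C_0\theta r_n\|A_n(y)\|$. Also $r_{n+1}\|A_{n+1}(y)\|\le\frac38r_n\|A_n(y)\|$. Thus $f_n$ converges uniformly to a continuous map $f$, and
\[
|f(y)-f_n(y)|=O(\theta r_n\|A_n(y)\|).
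\]
In particular $f(y)=y+O(\theta)$. Integrating \eqref{eq:near} along a segment and using this bound at both ends, we get
\begin{equation}\label{eq:affine}
f(y)-f(x)=A_n(x)(y-x)+O(\theta r_n\|A_n(x)\|)\qquad\text{if } |x-y|\le3dr_n.
\end{equation}

Let $|x-y|\le|x-z|=r$, where $r>0$. If $r\le1$, choose $n$ with $r_{n+1}<r\le r_n$ and put $A=A_n(x)$. If $r>1$, put $A=I$. By \eqref{eq:distortion} and Lemma \ref{lma:matrix}, in both cases
\begin{equation}\label{eq:twosided}
\begin{split}
|f(x)-f(y)|&\le(1+O(\theta))\|A\|r,\\
|f(x)-f(z)|&\ge(K^{-1/2}-O(\theta))\|A\|r.
\end{split}
\end{equation}
For small $\theta$, it follows that $f$ is injective and satisfies \eqref{eq:qc}. As $f$ is also proper, it is a homeomorphism of $\R^d$ by invariance of domain.

Finally, $a_n\le\|A_n\|\le\sqrt K a_n$. So \eqref{eq:affine} gives the second part of (b), and \eqref{eq:twosided} with $r=r_n$, together with \eqref{eq:qc}, gives (c).
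\end{proof}

\section{Minimal sets}\label{sec:minimal}

We now combine Lemma \ref{lma:count} with Proposition \ref{prop:squeeze}.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
We may assume that $t\le d$, as otherwise the conclusion is vacuous. By Lemma \ref{lma:blow}, the hypothesis of Lemma \ref{lma:count} holds. The conclusion of the theorem is unaffected by rescaling $F$, so let $\tau$ and $M$ be as in that lemma. Let $f$ be given by Proposition \ref{prop:squeeze}. In this proof we consider only cubes which meet $F$. For a cube $Q$ of level $n$, set
\[
\ell(Q)=r_n,\qquad a(Q)=\sup_{x\in F\cap Q}a_n(x),\qquad\omega(Q)=a(Q)\ell(Q).
\]
Then $\diam f(F\cap Q)\le C_1\omega(Q)$ and $\omega(Q)\le\ell(Q)$. If $Q$ is a child of $P$, then $\omega(Q)\ge\omega(P)/(C_1^2M)$ and $a(Q)\le a(P)$. If in addition $Q$ contains no point which is free at the level of $P$, then $a(Q)\le\kappa a(P)$.

Choose $D\ge d$ with $\kappa^DM^d\le1/4$. By Lemma \ref{lma:count}, the sum of $(a(Q)/a(P))^DM^{-\tau}$ over the children $Q$ of any cube $P$ is at most $1/2$. Iterating and summing over all levels gives
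\begin{equation}\label{eq:tree}
\sum_{Q\subseteq P}\Big(\frac{a(Q)}{a(P)}\Big)^D\Big(\frac{\ell(Q)}{\ell(P)}\Big)^\tau\le2.
\end{equation}
For $s>\tau$ put
\[
\alpha=\frac{s}{D+s-\tau}\in(0,1),\qquad p(s)=\alpha D=\alpha\tau+(1-\alpha)s.
\]
The function $p$ is continuous and $p(s)<s$. By \eqref{eq:tree} and H\"older's inequality, every collection $\mathcal Q$ of cubes in $P$ satisfies
\begin{equation}\label{eq:holder}
\sum_{Q\in\mathcal Q}\Big(\frac{\omega(Q)}{\omega(P)}\Big)^{p(s)}\le2\bigg(\sum_{Q\in\mathcal Q}\Big(\frac{\ell(Q)}{\ell(P)}\Big)^s\bigg)^{1-\alpha}.
\end{equation}
We show, for each of the four dimensions, that $\dim f(Z)\le p(s)$ whenever $Z\subseteq F$ and $s>\max\{\dim Z,\tau\}$. If $\dim Z\ge t$, then letting $s$ decrease to $\dim Z$ gives $\dim f(Z)\le p(\dim Z)<\dim Z$, as required. Below, $C$ denotes constants which do not depend on the cubes, points and radii considered.

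\emph{Hausdorff dimension.} For each of the finitely many cubes $P$ of level zero, $Z\cap P$ has covers $\mathcal Q$ for which the right side of \eqref{eq:holder} is arbitrarily small. Hence $\cH^{p(s)}(f(Z))=0$.

\emph{Upper box and packing dimensions.} Let $s>\ubd Z$, let $P$ have level zero, and let $\mathcal Q$ consist of all cubes in $P$ which meet $Z$. The right side of \eqref{eq:holder} is then finite. For $\rho<\omega(P)$, consider the maximal cubes $Q\in\mathcal Q$ with $\omega(Q)\le\rho$. They cover $Z\cap P$ and satisfy $\omega(Q)\ge\rho/C$, so there are at most $C(\omega(P)/\rho)^{p(s)}$ of them. Therefore, for all $\rho>0$,
\begin{equation}\label{eq:covering}
N_\rho(f(Z\cap P))\le C\max\{1,\omega(P)/\rho\}^{p(s)}.
\end{equation}
This gives $\ubd f(Z)\le p(s)$. The bound for the packing dimension follows by applying this to the pieces of a countable decomposition of $Z$.

\emph{Assouad dimension.} If $s>\ad Z$, then with the same choice of $\mathcal Q$ the right side of \eqref{eq:holder} is bounded uniformly over cubes $P$ of all levels. So \eqref{eq:covering} holds for every $P$. Let $x\in Z$ and $0<\rho<R$. It suffices to cover $Z\cap f^{-1}(B(f(x),R))$ by a bounded number of cubes $P$ with $\omega(P)\le CR$.

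If $C_1R\ge1$, use the cubes of level zero. Otherwise let $n$ be the largest integer with $a_n(x)r_n>C_1R$. Then $a_n(x)r_n\le CR$ by (a), and $f^{-1}(B(f(x),R))\subset B(x,r_n)$ by (c). This ball meets at most $3^d$ cubes $P$ of level $n$, and they satisfy $\omega(P)\le CR$ by (b). Hence $\ad f(Z)\le p(s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minimal}]
Quasiconformal maps of $\R^d$ are quasisymmetric, so (1) implies (2). If (3) fails, then Theorem \ref{thm:lower} with $t=s$ and $Z=F$ shows that (2) fails. By \eqref{eq:mono} every subset of a microset has Hausdorff dimension at most $s$, so (3) implies (4). Finally, let $\Pi\subseteq E\in\cG_F$ be a comb of Hausdorff dimension $s$. Theorem \ref{thm:comb} and \eqref{eq:mono} give
\[
s=\chd\Pi\le\cad E\le\cad F\le s,
\]
so (4) implies (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:attain}]
Suppose that $f$ attains the infimum. Then either $\ad f(F)=0$, or $f(F)$ satisfies condition (2) of Theorem \ref{thm:minimal}. In both cases $\ad f(F)=\cad f(F)=\cad F$.
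\end{proof}

\section{Further remarks and problems}

\subsection{Doubling metric spaces}\label{sec:metric}
A \emph{weak tangent} of a compact doubling metric space $(Y,\varrho)$ is a complete pointed Gromov--Hausdorff limit of spaces $(Y,\lambda_k\varrho,y_k)$ with $\lambda_k\to\infty$.

\begin{thm}
If $Y$ is a compact doubling metric space, then $\cad Y$ is the maximum of $\chd W$ over the weak tangents $W$ of $Y$.
\end{thm}

\begin{proof}
Every weak tangent satisfies $\chd W\le\cad Y$ by \cite[Proposition 6.1.7]{MT}. By Assouad's embedding theorem \cite[Chapter 12]{H}, there is a bi-Lipschitz map $g$ from $(Y,\varrho^{1/2})$ onto a compact set $F$ in some $\R^d$. Theorem \ref{thm:max} gives a microset $E=\lim_k(\lambda_kF+v_k)\cap[0,1]^d$ with $\lambda_k\to\infty$ and $\chd E=\cad F=\cad Y$.

Choose $y_k\in Y$ with $\lambda_kg(y_k)+v_k\in[0,1]^d$. Along a subsequence, the uniformly doubling spaces $(Y,\lambda_k^2\varrho,y_k)$ converge to a weak tangent $W$. The maps $\lambda_kg+v_k$ are uniformly bi-Lipschitz for the square roots of these metrics. By the Arzel\`a--Ascoli theorem, they subconverge to a quasisymmetric embedding of $W$ whose image contains $E$. Hence $\chd W\ge\chd E$.
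\end{proof}

\subsection{Sets which are minimal for Hausdorff dimension}
Theorem \ref{thm:lower} says nothing about a set with $\ad F=d$, because such a set has the whole cube as a microset. Proposition \ref{prop:squeeze} still applies. It shows that a set whose Hausdorff dimension cannot be lowered must come close to containing line segments at many points and scales.

\begin{prop}
Let $F\subset\R^d$ be compact, and suppose that for some $K>1$ we have $\hd f(F)\ge\hd F>0$ for all $K$-quasiconformal maps $f$. Then, for all integers $M\ge4$ and all $\beta>0$, the points of $F$ whose blocked levels have lower density at most $\beta$ form a set of Hausdorff dimension $\hd F$.
\end{prop}

\begin{proof}
Let $Z$ consist of the other points of $F$, let $f$ be given by Proposition \ref{prop:squeeze}, and write $\kappa^\beta=M^{-c}$. By (d), $Z$ is covered by the sets
\[
Z_j=\{x\in F:a_n(x)\le r_n^c\text{ for all } n\ge j\}.
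\]
By (b), $f$ is H\"older continuous with exponent $1+c$ on each $Z_j$. Thus $\hd f(Z)\le\hd F/(1+c)$, and so $\hd f(F\setminus Z)\ge\hd F$. The claim follows, since $f$ is Lipschitz on $F$ by (b) and (d).
\end{proof}

\subsection{Two questions}
Theorem \ref{thm:minimal} compares abstract and ambient deformations at a minimal set. We do not know whether Theorem \ref{thm:max} has an ambient version in the dimensions where wild sets exist.

\begin{ques}
Let $F\subset\R^d$ be compact, where $d\ge3$. Is it true that
\[
\inf_f\ad f(F)=\max_{E\in\cG_F}\ \inf_f\hd f(E),
\]
where both infima are over the quasiconformal maps of $\R^d$?
\end{ques}

The sets $\{\hd E:E\in\cG_F\}$ are exactly the non-empty analytic subsets of $[0,d]$ which contain their infimum and supremum \cite{BEK}. The corresponding set of conformal dimensions contains its supremum by Theorem \ref{thm:max}, and it avoids $(0,1)$ by \cite{Ko}.

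\begin{ques}
Which subsets of $\{0\}\cup[1,d]$ are of the form $\{\chd E:E\in\cG_F\}$ for a compact set $F\subset\R^d$?
\end{ques}

\end{document}
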